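\documentclass[10pt]{amsart}
\usepackage{amsmath,amsthm,amssymb}

\newtheorem{mtheo}{Theorem}
\renewcommand{\themtheo}{\Alph{mtheo}}
\newtheorem{mtheorem}{Theorem}
\newtheorem{mprop}[mtheorem]{Proposition}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{claim}[theorem]{Claim}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\def\bR{\mathbb R}\def\bZ{\mathbb Z}\def\bS{\mathbb S}\def\bP{\mathbb P}
\def\cE{\mathcal E}\def\cL{\mathcal L}\def\cP{\mathcal P}
\def\cM{\mathcal M}\def\cN{\mathcal N}\def\cH{\mathcal H}
\def\fE{\mathfrak E}\def\sk{\mathsf k}\def\eps{\varepsilon}
\def\SL{\mathrm{SL}(2,\bR)}
\def\SP{\mathrm{SP}^1_{\rm shyp}}

\begin{document}

\title[Analyticity of the entropy spectrum]{Analyticity of the entropy spectrum of Lyapunov exponents for nonhyperbolic step skew-products and $\mathrm{SL}(2,\mathbb R)$ cocycles}
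\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
D\'iaz, Gelfert, and Rams proved that, for transitive nonhyperbolic step skew-products with circle fibers, the entropy of the level sets of the fiber Lyapunov exponent is continuous, and concave on either side of zero. For $C^{1+\theta}$ fiber maps we show that on either side it is real analytic with negative second derivative, apart from at most one affine segment ending at zero. Each point of the analytic part is realized by exactly one ergodic measure. The restricted pressures have no phase transition except where their plateaus begin. The method covers every compactly supported, strongly irreducible, and proximal distribution on $\mathrm{SL}(2,\mathbb R)$, and proves a conjecture of Rush. An example shows that $C^1$ regularity is not enough.
\end{abstract}

\maketitle

\section{Introduction}

For a uniformly hyperbolic system, the entropy spectrum of a H\"older observable is analytic and each of its interior points is represented by a unique equilibrium state. We investigate how much of this survives when contraction and expansion are intermingled, so that zero lies inside the spectrum of exponents. We first present the results on spectra. The underlying results on pressures are stated in Section~\ref{s:results}.

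\subsection{Step skew-products with circle fibers}

Given $N\ge2$ diffeomorphisms $f_0,\dots,f_{N-1}$ of the circle, let $\Sigma_N=\{0,\dots,N-1\}^\bZ$ and
\[
F\colon\Sigma_N\times\bS^1\to\Sigma_N\times\bS^1,\qquad F(\xi,x)=(\sigma\xi,f_{\xi_0}(x)).
\]
Write $F^n(\xi,x)=(\sigma^n\xi,f^n_\xi(x))$. Let $\cL(\alpha)$ be the set of points at which $\frac1n\log|(f_\xi^n)'(x)|\to\alpha$ as $n\to\pm\infty$, and let
\[
\cE(\alpha)=h_{\rm top}(\cL(\alpha))
\]
be its entropy in the sense of Bowen. An invariant measure $\mu$ has entropy $h(\mu)$ and exponent $\chi(\mu)=\int\log|f'_{\xi_0}(x)|\,d\mu$.

D\'iaz, Gelfert, and Rams \cite{DGR19} studied the class $\SP$ of transitive maps $F$ with $C^1$ fiber maps that satisfy their covering and accessibility axioms CEC$\pm$ and Acc$\pm$. The model example is generated by a north-south map and an irrational rotation. They showed that the exponents fill an interval $[\alpha_{\min},\alpha_{\max}]$ with $0$ in its interior, and that $\cE$ is continuous, and concave on either side of $0$. For $\alpha\neq0$, the value $\cE(\alpha)$ is the supremum of the entropies of the ergodic measures with exponent $\alpha$. They left any further regularity of $\cE$ as an open question.

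\begin{mtheo}\label{t:A}
Let $F\in\SP$ have $C^{1+\theta}$ fiber maps for some $\theta>0$. There are numbers $\alpha_{\min}<\beta_-\le0\le\beta_+<\alpha_{\max}$ with the following properties.
\begin{itemize}
\item[a)] On $(\alpha_{\min},\beta_-)\cup(\beta_+,\alpha_{\max})$ the function $\cE$ is real analytic and $\cE''<0$. It is affine on $[\beta_-,0]$ and on $[0,\beta_+]$. It is $C^1$ on $(\alpha_{\min},\alpha_{\max})\setminus\{0\}$, and $|\cE'|\to\infty$ at $\alpha_{\min}$ and at $\alpha_{\max}$.
\item[b)] For each $\alpha\in(\alpha_{\min},\beta_-)\cup(\beta_+,\alpha_{\max})$, exactly one ergodic measure has exponent $\alpha$ and entropy $\cE(\alpha)$. It is the weak$\ast$ limit of every sequence of ergodic measures whose exponents tend to $\alpha$ and whose entropies tend to $\cE(\alpha)$.
\item[c)] The maximum $\log N$ of $\cE$ is attained at exactly two points, one in each of the two intervals in b). In particular, $\cE(0)<\log N$.
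\end{itemize}
\end{mtheo}

No proximality is assumed. The H\"older condition cannot be removed, see Proposition~\ref{p:C1}.

\subsection{Application to $\SL$ cocycles}

For $\mathbf A=(A_0,\dots,A_{N-1})\in\SL^N$, let $\cL^+_{\mathbf A}(\alpha)$ be the set of one-sided sequences with $\frac1n\log\|A_{\xi_{n-1}}\cdots A_{\xi_0}\|\to\alpha$. Let $\lambda_{\max}$ be the largest $\alpha$ for which this set is nonempty. Denote by $\lambda_1(\nu)$ the top Lyapunov exponent of a shift-invariant measure $\nu$. The results of \cite{DGR19} apply to an open and dense subset $\fE_{N,\rm shyp}$ of the elliptic cocycles. For these we need no additional hypothesis.

\begin{mtheo}\label{t:B}
For every $\mathbf A\in\fE_{N,\rm shyp}$, the function $\alpha\mapsto h_{\rm top}(\cL^+_{\mathbf A}(\alpha))$ is $C^1$ on $(0,\lambda_{\max})$. There is $\beta\ge0$, smaller than its maximum point, such that it is affine on $[0,\beta]$ and real analytic with negative second derivative on $(\beta,\lambda_{\max})$. For each $\alpha\in(\beta,\lambda_{\max})$, exactly one ergodic measure $\nu$ satisfies $\lambda_1(\nu)=\alpha$ and $h(\nu)=h_{\rm top}(\cL^+_{\mathbf A}(\alpha))$.
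\end{mtheo}

Our method needs neither ellipticity nor a finite alphabet. A subset of $\SL$ is \emph{strongly irreducible} if it preserves no nonempty finite subset of $\bP^1$. It is \emph{proximal} if the semigroup it generates contains a hyperbolic matrix. For a compactly supported probability measure $m$ on $\SL$, put
\[
\sk(t)=\lim_{n\to\infty}\frac1n\log\int\|A_n\cdots A_1\|^t\,dm(A_1)\cdots dm(A_n),
\qquad t_0=\inf\{t\colon \sk(t)>\inf\sk\}.
\]

\begin{mtheo}\label{t:C}
If the support of $m$ is compact, strongly irreducible, and proximal, then $t_0\in[-\infty,0)$. The function $\sk$ is constant on $(-\infty,t_0]$, and it is real analytic with $\sk''>0$ on $(t_0,\infty)$.
\end{mtheo}

That $\sk$ is analytic away from $t_0$ was conjectured by Rush \cite[Section 1]{Rus26}.

\subsection{Multifractal context}

The restricted variational principle of \cite{DGR19} was extended to $\alpha=0$ in \cite{DGR22}. For a class of partially hyperbolic diffeomorphisms, all entropies strictly below the spectrum are realized by ergodic measures \cite{DGRZ}. These results do not concern the smoothness of the spectrum, or the measures that lie on its graph. At maximal entropy, items b) and c) of Theorem~\ref{t:A} were proved in \cite{DGR19} under proximality. Closely related statements about that case are in \cite{Mal,TY}.

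For matrices, analyticity of $\sk$ near $0$ is due to Le Page \cite{LP}, and on $(0,\infty)$ to Guivarc'h and Le Page \cite{GL}. Negative parameters, which correspond to exponents between zero and the typical one, are harder. Rush \cite{Rus23} obtained unique equilibrium states for $t<0$ close to $0$, see also \cite{MV}. Mohammadpour and Quas \cite{MQ} treated all $t$ for one pair of parabolic matrices.

The strongest general result we know is in \cite{Rus26}. There Rush determines the parameter $t_c\in[-1,0)$ down to which Le Page's operator has a spectral gap on H\"older functions, and deduces that $\sk$ is analytic on $(t_c,\infty)$. As he points out, $t_0<t_c$ is possible. Theorem~\ref{t:C} covers the remaining range.

\subsection{Tools}

We count only orbit pieces that contract from their first step on, at some small rate $\eps$. We cut them at the times from which they again have this property. A block between two consecutive cuts returns almost all the contraction it gains. Therefore its weight $|f_w'|^q$ hardly depends on $q$, and the growth rate of the blocks is essentially bounded by the pressure at any larger parameter. Off the plateau this is a strict gap, and a renewal operator built from the blocks is analytic. Since the cuts depend discontinuously on the point in the fiber, we add a small independent noise to their definition. This makes the operator act on H\"older functions.

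Several ingredients have well-known models. The cuts are Pliss times. The decomposition parallels Kesten's irreducible bridges \cite{Kes} and the Ornstein--Zernike theory of polymers \cite{IV}. Renewal sequences of operators were brought into dynamics by Sarig \cite{Sar}. That a pressure gap should give uniqueness or analyticity is the theme of \cite{PR,BCFT,BCS}. Our contribution is to show that, in the present setting, such a gap exists at every parameter off the plateau, and to construct an operator that exploits it.

\subsection{Structure of the paper}

Section~\ref{s:setting} sets up an abstract pressure, whose analyticity is proved in Section~\ref{s:renewal}. Section~\ref{s:circle} checks the hypotheses for circle maps. Sections~\ref{s:skew} and~\ref{s:cocycles} treat skew-products and cocycles. The appendix contains the $C^1$ example.

\section{Precise statements of the results}\label{s:results}

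Let $\cM_{\rm erg,<0}$ be the set of $F$-ergodic measures with negative exponent, and let
\[
\cP_{<0}(q)=\sup\{h(\mu)+q\chi(\mu)\colon\mu\in\cM_{\rm erg,<0}\}.
\]
This function is convex and nonincreasing. Define $\cP_{>0}$ likewise. We use the assumption $F\in\SP$ only through the following facts from \cite[Sections 2--4]{DGR19}.
\begin{itemize}
\item[(F1)] Every forward orbit and every backward orbit of the family $\{f_i\}$ is dense in $\bS^1$. Some composition of the $f_i$ has a hyperbolic attracting fixed point, and some has a hyperbolic repelling one. No probability measure is invariant under all the $f_i$.
\item[(F2)] We have $\cP_{<0}(0)=\log N$, and $\cP_{<0}(q)=\cE(0)$ for all large $q$. The least exponent of an ergodic measure is $\alpha_{\min}$. For $\alpha\in[\alpha_{\min},0)$,
\[
\cE(\alpha)=\sup\{h(\mu)\colon\mu\text{ ergodic},\ \chi(\mu)=\alpha\}=\inf_{q\in\bR}\big(\cP_{<0}(q)-q\alpha\big).
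\]
The symmetric statements hold for positive exponents.
\end{itemize}
Let $D_-=\min\{q\colon\cP_{<0}(q)=\cE(0)\}$ and $D_+=\max\{q\colon\cP_{>0}(q)=\cE(0)\}$.

\begin{mtheorem}\label{t:1}
Under the hypotheses of Theorem~\ref{t:A} we have $D_+<0<D_-$. Moreover:
\begin{itemize}
\item[a)] On $(-\infty,D_-)$ the function $\cP_{<0}$ is real analytic and $\cP_{<0}''>0$.
\item[b)] For $q<D_-$, exactly one $\mu_q\in\cM_{\rm erg,<0}$ satisfies $h(\mu_q)+q\chi(\mu_q)=\cP_{<0}(q)$. Its exponent is $\cP_{<0}'(q)$. Every sequence in $\cM_{\rm erg,<0}$ along which $h+q\chi\to\cP_{<0}(q)$ converges weak$\ast$ to $\mu_q$.
\end{itemize}
The same holds for $\cP_{>0}$ on $(D_+,\infty)$.
\end{mtheorem}

\begin{mtheorem}\label{t:2}
Let $\mathbf A\in\SL^N$ be strongly irreducible and proximal, and define $\sk$ and $t_0$ from $m=\frac1N\sum_i\delta_{A_i}$. For every $t>t_0$, exactly one shift-invariant probability measure $\nu_t$ maximizes $h(\nu)+t\lambda_1(\nu)$. The maximum is $\log N+\sk(t)$, and $\lambda_1(\nu_t)=\sk'(t)$.
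\end{mtheorem}

\begin{mprop}\label{p:C1}
There is $F\in\SP$, with $N=2$, for which $\cP_{<0}$ is not analytic on $(-\infty,0)$ and $\cE$ has finite slope at $\alpha_{\min}$.
\end{mprop}

\begin{remark}
The segment $[\beta_-,0]$ is nontrivial exactly when $\cP_{<0}$ has a corner at $D_-$. We do not decide whether this can happen in $\SP$ or in $\fE_{N,\rm shyp}$. In the generality of Theorems~\ref{t:C} and~\ref{t:2} it does happen. The example of \cite{MQ} has a corner at $t_0$ and several equilibrium states for $t<t_0$. Thus the range $t>t_0$ in these two theorems is optimal.
\end{remark}

\section{Setting}\label{s:setting}

Let $\Omega$ and $X$ be compact metric spaces, and let $m$ be a finite Borel measure on $\Omega$ with full support. Let $(a,x)\mapsto T_a(x)$ be a continuous map $\Omega\times X\to X$ such that the maps $T_a$ have a common Lipschitz constant. Fix $\theta\in(0,1]$. Let $\cH$ be the space of continuous functions $\psi\colon\Omega\times X\to\bR$ that are $\theta$-H\"older in $x$, uniformly in $a$. We write $\|\cdot\|$ for the supremum norm of a function, $|g|_\theta$ for the H\"older constant, and $\|g\|_\theta=\|g\|+|g|_\theta$ for the norm of $C^\theta(X)$.

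For a word $w=(a_1,\dots,a_n)\in\Omega^n$ and $0\le k\le n$, put
\[
T_w^k=T_{a_k}\circ\dots\circ T_{a_1},\qquad T_w=T_w^n,\qquad S_k\psi(w,x)=\sum_{i=1}^k\psi(a_i,T_w^{i-1}x).
\]
Fix $\varphi\in\cH$, which plays the role of the logarithm of the derivative. For $\eps>0$ and $C\ge0$, let
\[
W_n(x;\eps,C)=\{w\in\Omega^n\colon S_k\varphi(w,x)\le C-\eps k\text{ for }0\le k\le n\}.
\]
We assume three properties.

\smallskip\noindent\textbf{(M) (Minimality).} For every $x$, the points $T_wx$ are dense in $X$.

\smallskip\noindent\textbf{(E) (Existence of contracting words).} There are $L\ge1$ and $c>0$ such that every $x$ admits $w\in\Omega^L$ with $S_L\varphi(w,x)\le-cL$.

\smallskip\noindent\textbf{(C) (Local contraction).} For all $\eps,C$ there are $\delta,\kappa,K>0$ such that $w\in W_n(x;\eps,C)$ and $d(x,y)\le\delta$ imply $d(T^k_wx,T^k_wy)\le Ke^{-\kappa k}d(x,y)$ for $0\le k\le n$.

\smallskip
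By (M) and compactness, each nonempty open set can be reached from all points by words of bounded length. In the situation of (C), each $\psi\in\cH$ satisfies the distortion bound
\begin{equation}\label{e:dist}
\sum_{i=1}^n\big|\psi(a_i,T_w^{i-1}x)-\psi(a_i,T_w^{i-1}y)\big|\le K'd(x,y)^\theta,\qquad K'=K'(\psi,\eps,C).
\end{equation}

Define the \emph{contracting pressure} $Q(\psi)=\sup_{\eps,C}Q(\psi;\eps,C)$, where
\[
Q(\psi;\eps,C)=\limsup_{n\to\infty}\frac1n\log Z_n(\psi;\eps,C),\qquad
Z_n(\psi;\eps,C)=\sup_{x\in X}\int_{W_n(x;\eps,C)}e^{S_n\psi(w,x)}\,dm^n(w).
\]
It is $1$-Lipschitz for the supremum norm, and $s\mapsto Q(\psi+s\varphi)$ is nonincreasing. Adding a coboundary $V(T_ax)-V(x)$ with $V\in C^\theta(X)$ to $\varphi$ changes the sums $S_k\varphi$ by a bounded amount. Hence it preserves (C) and all the numbers $Q(\psi+s\varphi)$. The next lemma is the usual construction of an adapted metric.

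\begin{lemma}\label{l:adapted}
After adding a coboundary, we have $\min_a\varphi(a,x)\le-c$ for every $x$.
\end{lemma}

\begin{proof}
The function $V(x)=\min_{0\le k<L}\min_{w\in\Omega^k}(S_k\varphi(w,x)+ck)$ is $\theta$-H\"older, and
\[
\min_a\big(\varphi(a,x)+c+V(T_ax)\big)=\min_{1\le k\le L}\min_{w\in\Omega^k}\big(S_k\varphi(w,x)+ck\big)\le V(x).
\]
Indeed, by (E) the term $k=L$ is at most $0$, which is the term $k=0$ of $V(x)$.
\end{proof}

With this normalization, uniform continuity and full support give
\begin{equation}\label{e:m0}
\inf_x m\{a\colon\varphi(a,x)<-c/2\}>0.
\end{equation}
In particular, $Q$ is finite.

\begin{lemma}\label{l:pliss}
For every $\psi\in\cH$ we have $Q(\psi)=\lim_{\eps\to0}Q(\psi;\eps,0)$. If $s,\eps>0$ satisfy $Q(\psi+s\varphi)+s\eps<Q(\psi)$, then $Q(\psi)=Q(\psi;\eps,0)$.
\end{lemma}

\begin{proof}
Cut $w\in W_n(x;\eps',C)$ at an index $j\in\{0,\dots,n\}$ that maximizes $S_j\varphi(w,x)+\eps j$. The second part belongs to $W_{n-j}(T_w^jx;\eps,0)$. The first part belongs to $W_j(x;\eps',C)$ and satisfies $S_j\varphi\ge-\eps j$.

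If $\eps<\eps'$, then $j\le C/(\eps'-\eps)$, so $Q(\psi;\eps',C)\le Q(\psi;\eps,0)$. This gives the first claim. For arbitrary $\eps'$ we get
\[
Z_n(\psi;\eps',C)\le\sum_{j=0}^ne^{s\eps j}Z_j(\psi+s\varphi;\eps',C)\,Z_{n-j}(\psi;\eps,0).
\]
Hence $Q(\psi)\le\max\{Q(\psi+s\varphi)+s\eps,\,Q(\psi;\eps,0)\}$, which gives the second claim.
\end{proof}

\section{Renewal operators: Analyticity of the contracting pressure}\label{s:renewal}

For $\eps>0$, consider the Borel set
\[
X_\eps=\bigcap_{j\ge1}\bigcup_{n\ge j}\{T_wx\colon x\in X,\ w\in\Omega^n,\ S_n\varphi(w,x)\le-\eps n\}.
\]

\begin{theorem}\label{t:abstract}
Assume (M), (E), and (C). Let $\psi\in\cH$ satisfy $Q(\psi+s\varphi)<Q(\psi)$ for some $s>0$. For $\eta\in\cH$, put $p_\eta(z)=Q(\psi+z\eta)$.
\begin{itemize}
\item[a)] Each $p_\eta$ is real analytic near $0$.
\item[b)] There is a probability measure $\hat\mu$ on $\Omega\times X$ such that $p_\eta'(0)=\int\eta\,d\hat\mu$ for all $\eta\in\cH$. It is carried by $\Omega\times\bigcup_{\eps>0}X_\eps$.
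\item[c)] Either $p_\varphi''(0)>0$, or $p_\varphi$ is affine on all of $\bR$.
\end{itemize}
\end{theorem}

The statement is unaffected by adding a coboundary to $\varphi$, so we normalize $\varphi$ as in Lemma~\ref{l:adapted}.

\smallskip\noindent\emph{Choice of quantifiers.} Take any $\eps\in(0,c/4)$ with $Q(\psi+s\varphi)+2s\eps<Q(\psi)$. Given $\eta$, write $\psi_z=\psi+z\eta$, and choose $b\in\bR$ and $z_0>0$ such that
\begin{equation}\label{e:b}
Q(\psi+s\varphi)+2s\eps+z_0\|\eta\|<b<Q(\psi)-z_0\|\eta\|.
\end{equation}
By Lemma~\ref{l:pliss}, for real $|z|<z_0$ we have
\begin{equation}\label{e:same}
Q(\psi_z;2\eps,0)=Q(\psi_z;\eps,0)=Q(\psi_z)>b.
\end{equation}

\subsection{Randomized cuts}

Call a real sequence $(Y_0,\dots,Y_n)$, $n\ge1$, \emph{descending} if $Y_k<Y_0$ for $1\le k\le n$. Call it a \emph{block} if $Y_k\le Y_n<Y_0$ for $1\le k\le n$.

\begin{lemma}\label{l:blocks}
A sequence is descending if and only if there are $0=n_0<\dots<n_j=n$ such that each $(Y_{n_{i-1}},\dots,Y_{n_i})$ is a block. These indices are unique.
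\end{lemma}

\begin{proof}
Given such indices, we have $Y_k\le Y_{n_1}<Y_0$ for $1\le k\le n_1$, and $Y_k<Y_{n_1}$ for $k>n_1$. So the sequence is descending, and $n_1$ is the last index at which $\max_{k\ge1}Y_k$ is attained. Conversely, cutting a descending sequence at that index leaves a block followed by a descending or trivial sequence. Induction finishes the proof.
\end{proof}

Let $u_1,u_2,\dots$ be independent and uniformly distributed in $[\eps,2\eps]$. For $w\in\Omega^n$, let $r_{j,n}(w,x)$ be the probability that
\[
Y_k=S_k\varphi(w,x)+u_1+\dots+u_k,\qquad0\le k\le n,
\]
is descending and consists of exactly $j$ blocks. These weights have three properties. First,
\begin{equation}\label{e:sandwich}
\mathbf 1_{W_n(x;2\eps,0)}(w)\le\sum_{j\ge1}r_{j,n}(w,x)\le\mathbf 1_{W_n(x;\eps,0)}(w).
\end{equation}
Second, the total increment of a block is at least its first increment, hence at least $-\|\varphi\|$. Therefore
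\begin{equation}\label{e:neutral}
r_{j,n}(w,x)>0\quad\Longrightarrow\quad S_n\varphi(w,x)\ge-j\|\varphi\|-2\eps n.
\end{equation}
Third, $r_{j,n}$ is the probability that the vector of increments lies in a fixed Borel subset of $\bR^n$. Translating the law of one $u_i$ by $t$ changes such a probability by at most $|t|/\eps$. So $r_{j,n}$ is continuous in $(w,x)$, and
\begin{equation}\label{e:tv}
|r_{j,n}(w,x)-r_{j,n}(w,y)|\le\frac1\eps\sum_{i=1}^n\big|\varphi(a_i,T_w^{i-1}x)-\varphi(a_i,T_w^{i-1}y)\big|.
\end{equation}

\subsection{The renewal operator}

For complex $p$ and $z$, define
\[
R_{j,n}(z)g(x)=\int r_{j,n}(w,x)\,e^{S_n\psi_z(w,x)}g(T_wx)\,dm^n(w),\qquad
R_{p,z}=\sum_{n\ge1}e^{-pn}R_{1,n}(z).
\]
By Lemma~\ref{l:blocks} and independence, $r_{j,n}$ is the sum, over all divisions of $w$ into $j$ consecutive words, of the product of their weights $r_{1,\cdot}$ taken along the orbit of $x$. Hence
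\begin{equation}\label{e:renewal}
R_{p,z}^{\,j}=\sum_{n\ge j}e^{-pn}R_{j,n}(z).
\end{equation}

\begin{lemma}\label{l:LY}
On the domain $\operatorname{Re}p>b$, $|z|<z_0$, these series converge in the operator norm of $C^\theta(X)$, and $R_{p,z}$ is holomorphic. For real $(p,z)$ in this domain there are constants $C_j$ such that
\[
\|R_{p,z}^{\,j}g\|_\theta\le K^\theta e^{-\kappa\theta j}\,\|R_{p,z}^{\,j}1\|\,|g|_\theta+C_j\|g\|,
\]
where $\delta,\kappa,K$ are given by (C) for the pair $(\eps,0)$.
\end{lemma}

\begin{proof}
Below, $C_j$ denotes constants that do not depend on $n$. Write $G(w,x)=r_{j,n}(w,x)e^{S_n\psi_z(w,x)}$ and $E(x)=\{w\colon r_{j,n}(w,x)>0\}$. By \eqref{e:sandwich}, \eqref{e:neutral}, and \eqref{e:b},
\[
\int_{E(x)}|e^{S_n\psi_z(w,x)}|\,dm^n(w)\le e^{sj\|\varphi\|+(2s\eps+z_0\|\eta\|)n}Z_n(\psi+s\varphi;\eps,0)\le C_je^{bn}.
\]
In particular, $\|R_{j,n}(z)g\|\le C_je^{bn}\|g\|$.

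Let $d(x,y)\le\delta$. For $w\in E(x)$, the bounds \eqref{e:dist} and \eqref{e:tv} give
\[
|G(w,x)-G(w,y)|\le{\rm const}\cdot|e^{S_n\psi_z(w,x)}|\,d(x,y)^\theta.
\]
For $w\in E(y)$ the same holds with $x$ and $y$ exchanged. For all other $w$ the difference vanishes. Moreover, (C) gives $|g(T_wx)-g(T_wy)|\le K^\theta e^{-\kappa\theta n}|g|_\theta\,d(x,y)^\theta$ for $w\in E(x)$. Since $n\ge j$, we obtain
\[
\frac{|R_{j,n}(z)g(x)-R_{j,n}(z)g(y)|}{d(x,y)^\theta}\le K^\theta e^{-\kappa\theta j}|g|_\theta\int|G(w,x)|\,dm^n(w)+C_je^{bn}\|g\|.
\]
For $d(x,y)>\delta$ this inequality follows from the supremum bound.

Thus $R_{j,n}(z)$ has norm at most $C_je^{bn}$ on $C^\theta(X)$. Each $R_{j,n}(z)$ is entire in $z$, as one sees by expanding $e^{zS_n\eta(w,\cdot)}$ in the Banach algebra $C^\theta(X)$. This proves convergence and holomorphy. For real parameters we have $G\ge0$, and summing the last inequality against $e^{-pn}$ gives the stated estimate.
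\end{proof}

For real $(p,z)$ the operator $R_{p,z}$ is positive. Its spectral radius on $C(X)$ is $\rho(p,z)=\lim_j\|R_{p,z}^{\,j}1\|^{1/j}$.

\begin{lemma}\label{l:PF}
For real $p>b$ and $|z|<z_0$, the number $\rho=\rho(p,z)$ is a positive, isolated, algebraically simple eigenvalue of $R=R_{p,z}$ on $C^\theta(X)$. It has a strictly positive eigenfunction $H$. There is a fully supported probability measure $\nu$ with $R^*\nu=\rho\nu$.
\end{lemma}

\begin{proof}
We have $r_{1,1}(a,x)=1$ whenever $\varphi(a,x)<-c/2$. By \eqref{e:m0}, it follows that $\inf R1>0$, and so $\rho>0$.

We next show that $R$ is irreducible: for every $x$ and every nonempty open set $U$, there is $j$ with $R^j\mathbf 1_U(x)>0$. Starting at $x$, choose $n$ successive letters with $\varphi\le-c$. Then enter $U$ by a word whose length is bounded independently of $n$. If $n$ is large, the resulting word satisfies $S_k\varphi<-2\eps k$ for all $k\ge1$. These conditions are open in the word, and $m$ has full support. So irreducibility follows from \eqref{e:sandwich} and \eqref{e:renewal}.

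The Schauder--Tychonoff theorem gives a probability measure $\nu$ with $R^*\nu=\rho'\nu$ and $0<\rho'\le\rho$. By irreducibility, $\nu$ has full support.

Hennion's theorem \cite{Hen} says that bounds $\|R^jg\|_\theta\le c_j\|g\|_\theta+C_j\|g\|$ force the essential spectral radius on $C^\theta(X)$ to be at most $\liminf c_j^{1/j}$. By Lemma~\ref{l:LY}, this radius is at most $e^{-\kappa\theta}\rho<\rho$. The spectral radius on $C^\theta(X)$ is at least $\rho$, so it is the modulus of an eigenvalue. A corresponding eigenfunction $g$ is continuous, so this modulus equals $\rho$.

Put $H=|g|$. Then $RH\ge\rho H$. Integrating against $\nu$ gives $\rho'=\rho$, and then $RH=\rho H$. By irreducibility, a nonnegative solution of this equation is either zero or strictly positive. Thus $H>0$.

If $g$ is any real solution of $Rg=\rho g$, then $g-\min(g/H)H$ is a nonnegative solution with a zero, so it vanishes. Finally, $(R-\rho)g=H$ has no solution, because $\nu(H)>0$.
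\end{proof}

\subsection{Proof of Theorem~\ref{t:abstract}}

\emph{Item a).} A simple isolated eigenvalue of a holomorphic family continues holomorphically, together with an eigenfunction \cite[Chapter VII]{Kat}. We apply this at any real $(p,z)$. At nearby real parameters the continued eigenfunction can be taken real and close to $H$. It is then positive, so its eigenvalue is $\rho$. Hence $\rho(p,z)$ is real analytic, and
\[
\partial_p\rho=-\frac1{\nu(H)}\sum_{n\ge1}ne^{-pn}\nu(R_{1,n}(z)H)<0.
\]

By \eqref{e:renewal} we have $\sum_{j\ge1}R_{p,z}^{\,j}1=\sum_ne^{-pn}g_n$, where $g_n=\sum_jR_{j,n}(z)1\ge0$. By \eqref{e:sandwich} and \eqref{e:same}, $\limsup\frac1n\log\|g_n\|=Q(\psi_z)$. If $p>Q(\psi_z)$, the series is bounded on $X$, so $\rho\le1$. If $b<p<Q(\psi_z)$, it is unbounded, so $\rho\ge1$. Therefore
\[
\rho(p_\eta(z),z)=1,
\]
and the implicit function theorem proves a).

\smallskip\emph{Item b).} Let $H_z>0$ be an analytic family of fixed functions of $R_{p_\eta(z),z}$. Let $\nu$ be the eigenmeasure at $z=0$, and normalize so that $\nu(H_0)=1$. On triples $(n,w,x)$ with $w\in\Omega^n$, consider the measure
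\[
d\Pi=r_{1,n}(w,x)\,e^{S_n\psi(w,x)-nQ(\psi)}H_0(T_wx)\,dm^n(w)\,d\nu(x).
\]
It is a probability measure and does not depend on $\eta$. Under $\Pi$, both $x$ and $T_wx$ have law $H_0\nu$, and $n$ has an exponential tail. With $v_z=\log(H_z/H_0)$, the eigenvalue equation gives
\[
\int\exp\Big(zS_n\eta(w,x)-n\big(p_\eta(z)-p_\eta(0)\big)+v_z(T_wx)-v_z(x)\Big)\,d\Pi=1.
\]
The exponential tail allows us to differentiate twice at $z=0$. Terms of the form $g(T_wx)-g(x)$ have integral zero. Writing $\dot v=\partial_zv_z|_{z=0}$, we get
\begin{equation}\label{e:deriv}
p_\eta'(0)\int n\,d\Pi=\int S_n\eta\,d\Pi,\qquad p_\eta''(0)\int n\,d\Pi=\int\Delta^2\,d\Pi,
\end{equation}
where $\Delta=S_n\eta(w,x)-np_\eta'(0)+\dot v(T_wx)-\dot v(x)$.

The first identity defines $\hat\mu$. Since $\nu$ is fixed by the adjoint of every power of $R_{Q(\psi),0}$, formulas \eqref{e:renewal} and \eqref{e:sandwich} give $\nu(X_\eps)=1$. The $X$-marginal of $\hat\mu$ is therefore carried by images of $X_\eps$ under finite words. These images lie in $X_{\eps/2}$.

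\smallskip\emph{Item c).} Let $\eta=\varphi$, and suppose that $p_\varphi''(0)=0$. By \eqref{e:deriv}, continuity, and full support, $\Delta$ vanishes wherever $r_{1,n}>0$. By \eqref{e:sandwich}, every $w\in W_n(x;2\eps,0)$ can be divided into words of positive weight $r_{1,\cdot}$. Summing along this division gives
\[
|S_n\varphi(w,x)-np_\varphi'(0)|\le2\|\dot v\|.
\]
Together with \eqref{e:same}, this shows that $Q(\psi+t\varphi;2\eps,0)=Q(\psi)+tp_\varphi'(0)$ for every $t\in\bR$. The argument applies to all sufficiently small $\eps$, and the right-hand side does not depend on $\eps$. By Lemma~\ref{l:pliss}, $p_\varphi$ is affine. \qed

\section{Circle diffeomorphisms}\label{s:circle}

Let $T_a=f_a$, $a\in\Omega$, be circle diffeomorphisms, jointly continuous in $(a,x)$. Assume that $\varphi(a,x)=\log|f_a'(x)|$ is continuous and uniformly $\theta$-H\"older in $x$. A \emph{minimal set} is a nonempty compact forward invariant set in which every forward orbit is dense.

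\begin{lemma}\label{l:axioms}
Property (C), and hence \eqref{e:dist}, holds on $\bS^1$. If a minimal set $\Lambda$ contains a hyperbolic attracting fixed point of some composition $f_v$, then (M), (E), and (C) hold on $\Lambda$.
\end{lemma}

\begin{proof}
Choose $\delta_0$ so that each $\varphi(a,\cdot)$ varies by at most $\eps/2$ on arcs of length $\delta_0$, and put $\delta=e^{-C}\delta_0$. Let $w\in W_n(x;\eps,C)$ and $d(x,y)\le\delta$. By induction on $k$, the image under $f_w^k$ of the short arc from $x$ to $y$ has length at most $e^{C-\eps k/2}d(x,y)\le\delta_0$. This is (C).

For (E), take an open arc $I$ about the fixed point, with $f_v(I)\subset I$ and $\sup_I|f_v'|<1$. From any $x\in\Lambda$, enter $I$ in a bounded number of steps and then repeat $v$. Along this sequence $S_L\varphi$ decreases linearly in $L$, uniformly in $x$.
\end{proof}

The next lemma uses the classical argument with unitary operators, which goes back to Furstenberg \cite{Fur}.

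\begin{lemma}\label{l:L2}
If no probability measure on $\bS^1$ is invariant under all the $f_a$, then $Q(\varphi/2)<\log m(\Omega)$.
\end{lemma}

\begin{proof}
We may assume that $m(\Omega)=1$. The operators $U_ag=|f_a'|^{1/2}\,g\circ f_a$ are unitary on $L^2(\bS^1)$. Suppose that $U=\int U_a\,dm$ has spectral radius $1$. Then there are $\zeta$ with $|\zeta|=1$ and unit vectors $g_i$ such that $Ug_i-\zeta g_i\to0$. Hence
\[
\int\|U_ag_i-\zeta g_i\|_{L^2}^2\,dm(a)=2-2\operatorname{Re}\langle Ug_i,\zeta g_i\rangle\to0.
\]
Any weak$\ast$ limit of the measures $|g_i|^2dx$ is then invariant under almost every $f_a$. By continuity it is invariant under all of them, a contradiction.

So $\langle U^n1,1\rangle=\iint|f_w'(y)|^{1/2}\,dy\,dm^n(w)$ decays at a fixed exponential rate. For $w\in W_n(x;\eps,C)$, the bound \eqref{e:dist} gives $|f_w'(x)|^{1/2}\le C'\int|f_w'(y)|^{1/2}dy$, with $C'=C'(\eps,C)$. The lemma follows.
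\end{proof}

\section{Restricted pressures: Proof of Theorems~\ref{t:1} and~\ref{t:A}}\label{s:skew}

Let $\Omega=\{0,\dots,N-1\}$, with counting measure. Assume that the fiber maps are $C^{1+\theta}$, and let $\Lambda$ be as in Lemma~\ref{l:axioms}. Let $\cN$ be the set of measures in $\cM_{\rm erg,<0}$ that are carried by $\Sigma_N\times\Lambda$.

Denote by $\pi$ the projection to $\Sigma_N$. Compositions of circle homeomorphisms produce no entropy in the fibers, so $h(\mu)=h(\pi_*\mu)$ by the Ledrappier--Walters formula \cite{LW}. In particular, entropy is upper semicontinuous.

To have enough potentials, we include the past in the state. Let $\Sigma_N^-$ be the space of left-infinite sequences, and put
\[
X=\{(\xi^-,x)\in\Sigma_N^-\times\bS^1\colon f_\xi^{-n}(x)\in\Lambda\text{ for all }n\ge0\},\qquad T_a(\xi^-,x)=(\xi^-a,f_a(x)).
\]
We use the maximum metric. The set $X$ is compact and forward invariant, and it contains the periodic point. Hence it projects onto $\Lambda$, and $Q(q\varphi)$ is the same on $X$ as on $\Lambda$.

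Properties (E) and (C) pass to $X$, because $T_a$ contracts the first coordinate. So does (M). To approach $(\xi^-,x)$, take a long final segment $u$ of $\xi^-$, move the fiber coordinate close to $f_u^{-1}(x)\in\Lambda$, and then apply $u$.

Setting $a=\xi_0$, we view elements of $\cH$ as functions on the compact $F$-invariant set $\hat X=\{(\xi,x)\colon(\xi^-,x)\in X\}$. This set carries every measure in $\cN$.

\subsection{A variational principle}

The following proof is a standard horseshoe construction, in the spirit of the skeletons of \cite{DGR17}.

\begin{proposition}\label{p:vp}
For every $\psi\in\cH$ we have $Q(\psi)=\sup_{\mu\in\cN}\big(h(\mu)+\int\psi\,d\mu\big)$.
\end{proposition}

\begin{proof}
Let $\mu\in\cN$, $\eps=|\chi(\mu)|/2$, and $\gamma>0$. By the Birkhoff and Shannon--McMillan--Breiman theorems, there are $C$ and a set $G$ of positive measure on which, for all $n$,
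\[
S_n\varphi\le C-\eps n,\qquad S_n\psi\ge n\Big(\int\psi\,d\mu-\gamma\Big)-C,\qquad\pi_*\mu[\xi_0\dots\xi_{n-1}]\le e^{C-n(h(\mu)-\gamma)}.
\]
Shrink $G$ so that its projection to $X$ has diameter at most the number $\delta$ from (C), and fix $y$ in this projection. At least $\mu(G)e^{n(h(\mu)-\gamma)-C}$ words $w=(\xi_0,\dots,\xi_{n-1})$ arise from points of $G$. By \eqref{e:dist}, they lie in $W_n(y;\eps,C')$ and satisfy $S_n\psi(w,y)\ge n(\int\psi\,d\mu-\gamma)-C'$, with $C'$ independent of $n$. Thus $Q(\psi)\ge h(\mu)+\int\psi\,d\mu-2\gamma$.

Conversely, fix $\eps$, $C$, and the corresponding $\delta$. By (M) and compactness, there is $\ell$ such that any point can be brought within $\delta/2$ of any other in at most $\ell$ steps. Let $y\in X$, and let $B$ be the closed $\delta$-ball about $y$. Assume that $W_n(y;\eps,C)$ is nonempty.

Extend each $w\in W_n(y;\eps,C)$ by at most $\ell$ letters to a word $w'$ with $d(T_{w'}y,y)\le\delta/2$. For $n$ large, independently of $y$, properties (C) and \eqref{e:dist} give $T_{w'}(B)\subset B$ and, on $B$,
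\[
S_{|w'|}\varphi(w',\cdot)\le C'-\eps n<0,\qquad S_{|w'|}\psi(w',\cdot)\ge S_n\psi(w,y)-C'.
\]
Select a subfamily $W$ whose extensions have a common length $n'$ and which carries at least a fraction $1/(\ell+1)$ of $\sum_we^{S_n\psi(w,y)}$.

Consider the points of $\hat X$ whose sequence is a bi-infinite concatenation of the words $w'$, $w\in W$, and whose $F^{n'}$-orbit projects into $B$. They form a compact $F^{n'}$-invariant set. Since $T_{w'}(B)\subset B$, this set factors onto the full shift over $W$. Lift the Bernoulli measure with weights proportional to $e^{S_n\psi(w,y)}$ to an $F^{n'}$-ergodic measure, and average it over $n'$ iterates. We obtain $\mu\in\cN$ with
\[
n'\Big(h(\mu)+\int\psi\,d\mu\Big)\ge\log\sum_{w\in W_n(y;\eps,C)}e^{S_n\psi(w,y)}-\log(\ell+1)-C'.
\]
As $n\le n'\le n+\ell$, the remaining inequality follows.
\end{proof}

\subsection{Equilibrium states}

\begin{proposition}\label{p:eq}
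Let $P(q)=Q(q\varphi)$, and suppose that $P(q)>\inf P$. Then exactly one $\mu_q\in\cN$ satisfies $h(\mu_q)+q\chi(\mu_q)=P(q)$. Its exponent is $P'(q)$. Every sequence $\mu_i\in\cN$ with $h(\mu_i)+q\chi(\mu_i)\to P(q)$ converges to $\mu_q$.
\end{proposition}

\begin{proof}
Since $P$ is nonincreasing, Theorem~\ref{t:abstract} applies to $\psi=q\varphi$. Sequences $(\mu_i)$ as in the statement exist by Proposition~\ref{p:vp}. Let $\mu$ be a limit point of one of them. The same proposition gives
\[
Q(q\varphi+z\eta)\ge P(q)+z\int\eta\,d\mu\qquad\text{for all }\eta\in\cH,\ z\in\bR.
\]
Differentiability at $z=0$ forces $\int\eta\,d\mu=\int\eta\,d\hat\mu$. The functions $\eta\circ F^n$, with $\eta\in\cH$ and $n\ge0$, are dense in $C(\hat X)$. So $\mu$ is determined by $\hat\mu$, and all such sequences converge to one invariant measure $\mu_q$. It satisfies $\chi(\mu_q)=P'(q)$ and, by upper semicontinuity, $h(\mu_q)+q\chi(\mu_q)\ge P(q)$.

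If $(\xi^-,x)=T_wy$ with $|w|=n$, then $S_n\varphi(w,y)=\sum_{i=1}^n\varphi(F^{-i}(\xi,x))$. Hence Theorem~\ref{t:abstract}~b) and the Birkhoff theorem for $F^{-1}$ show that almost every ergodic component of $\mu_q$ has negative exponent, and so lies in $\cN$. For these components $h+q\chi\le P(q)$, so equality holds almost surely.

Finally, any measure in $\cN$ for which equality holds is $\mu_q$, as one sees by taking a constant sequence. Thus $\mu_q$ is ergodic, belongs to $\cN$, and is the only maximizer.
\end{proof}

\subsection{Proof of Theorem~\ref{t:1}}

By (F1) we may take $\Lambda=\bS^1$. Then $\cN=\cM_{\rm erg,<0}$ and $P=\cP_{<0}$. By (F2), the inequality $P(q)>\inf P$ holds exactly for $q<D_-$. Lemma~\ref{l:L2} gives $P(1/2)<\log N=P(0)$, so $D_->0$. The function $P$ is nonconstant and eventually constant, hence not affine. Items a) and b) now follow from Theorem~\ref{t:abstract} and Proposition~\ref{p:eq}.

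Reversing sequences conjugates $F^{-1}$ to the step skew-product generated by the maps $f_i^{-1}$. This preserves entropies and changes the sign of exponents. Since (F1) and (F2) are symmetric, the statements about $\cP_{>0}$ follow. \qed

\subsection{Proof of Theorem~\ref{t:A}}

By symmetry, it suffices to consider $\alpha\le0$. Let $P=\cP_{<0}$ and $\beta_-=\lim_{q\nearrow D_-}P'(q)\le0$. Since entropy is bounded, $P(q)/q\to\alpha_{\min}$ as $q\to-\infty$. By Theorem~\ref{t:1}, $P'$ is therefore an analytic diffeomorphism from $(-\infty,D_-)$ onto $(\alpha_{\min},\beta_-)$. For $\alpha=P'(q)$, (F2) gives
\[
\cE(\alpha)=P(q)-q\alpha,\qquad\cE'(\alpha)=-q,\qquad\cE''(\alpha)=-1/P''(q).
\]
For $\alpha\in[\beta_-,0]$, the function $P(q)-q\alpha$ is minimal at $q=D_-$, so $\cE(\alpha)=\cE(0)-D_-\alpha$. The two formulas have matching derivatives at $\beta_-$. This proves a).

For $\alpha=P'(q)$, the measure $\mu_q$ has exponent $\alpha$ and entropy $\cE(\alpha)$. Along any sequence as in b), the exponents are eventually negative and $h+q\chi\to P(q)$. So b) follows from Theorem~\ref{t:1}~b).

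Since $D_->0$, the formulas above show that $\cE$ has a unique maximum point in $[\alpha_{\min},0]$. This point is $P'(0)<\beta_-$, and the value there is $P(0)=\log N$. This proves c). \qed

\section{Matrix cocycles: Proof of Theorems~\ref{t:C}, \ref{t:2}, and~\ref{t:B}}\label{s:cocycles}

Let $m$ be a probability measure with full support on $\Omega$. Let $a\mapsto A_a\in\SL$ be continuous, with strongly irreducible and proximal image. Write $A_w=A_{a_n}\cdots A_{a_1}$, and let $f_A$ be the action of $A$ on $\bP^1$ with the angle metric. We have $f_A'(x)=|Ax|^{-2}$ for unit vectors $x$. If $s(A)$ is a most contracted direction of $A$, then
\begin{equation}\label{e:lin}
\|A\|^{-2}\le f_A'(x)\le\|A\|^{-2}\big(\sin d(x,s(A))\big)^{-2}.
\end{equation}

Fix a hyperbolic product $A_*$, with attracting direction $x^+$ and repelling direction $x^-$. Fix a minimal set $\Lambda$. By strong irreducibility, all forward and backward orbits are infinite. So $\Lambda$ contains a point other than $x^-$, and therefore it contains $x^+$. Thus Lemma~\ref{l:axioms} applies.

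A common invariant probability measure would be carried by $\{x^+,x^-\}$, which strong irreducibility excludes. Thus Lemma~\ref{l:L2} applies as well.

\subsection{Identification of the pressure}

\begin{proposition}\label{p:k}
On $\Lambda$ we have $Q(q\varphi)=\sk(-2q)$ for every $q\in\bR$.
\end{proposition}

\begin{proof}
Let $w\in W_n(x;\eps,C)$, and take $\delta\le\pi/4$ as in (C) on $\bP^1$. One of the two points $x\pm\delta$ is at distance at least $\delta$ from $s(A_w)$. By \eqref{e:dist} and \eqref{e:lin}, the ratio of $f_w'(x)$ to $\|A_w\|^{-2}$ lies between $1$ and a constant depending only on $\eps$ and $C$. Hence $Q(q\varphi)\le\sk(-2q)$.

For the converse we use a variant of the lemma of Abels, Margulis, and Soifer \cite{AMS}. Sert \cite{Ser} uses that lemma for a similar purpose.

\begin{claim}
There are a closed arc $I$ about $x^+$, a constant $c_0>0$, and nonempty open sets $U_1,U_2,V_1,V_2$, each consisting of words of one length, with the following property. For every $A\in\SL$ there are $i,j$ such that, for all $u\in U_i$ and $v\in V_j$, the map $g=f_v\circ f_A\circ f_u$ satisfies
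\[
g(I)\subset I\qquad\text{and}\qquad c_0\|A\|^{-2}\le g'\le\tfrac12\|A\|^{-2}\ \text{ on }I.
\]
\end{claim}

\begin{proof}
Choose nonempty words $u_1,u_2,v_1,v_2$ and $r>0$ such that the points $y_i=f_{u_i}(x^+)$ and $z_j=f_{v_j}^{-1}(x^-)$ satisfy $d(y_1,y_2)\ge4r$ and $d(z_1,z_2)\ge4r$. Let $J_i$ be the ball of radius $r\sin^2r$ about $y_i$. Choose $I$ and neighborhoods $U_i$ of $u_i$ such that $f_u(I)\subset J_i$ for all $u\in U_i$.

Given $A$, pick $i$ with $d(y_i,s(A))\ge2r$, and then $j$ with $d(f_A(y_i),z_j)\ge2r$. By \eqref{e:lin}, we have $\|A\|^{-2}\le f_A'\le\|A\|^{-2}/\sin^2r$ on $J_i$. Hence $f_A(J_i)$ lies in the compact set $K_j=\{x\colon d(x,z_j)\ge r\}$.

The set $f_{v_j}(K_j)$ does not contain $x^-$. So, for large $\ell$, the map $f_{A_*}^\ell\circ f_{v_j}$ sends $K_j$ into the interior of $I$, with derivative as small as we wish. Fix such an $\ell$, and let $V_j$ be a small neighborhood of the corresponding word. These choices do not depend on $A$, and the chain rule gives the bounds on $g'$.
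\end{proof}

Fix $n$, and divide $\Omega^n$ into four Borel classes according to the pair $(i,j)$ assigned to $A_w$. One class $W$ carries at least a quarter of $\int\|A_w\|^{-2q}\,dm^n$. The words in $U_i\times W\times V_j$ have a common length $n'=n+O(1)$. By the claim, every concatenation of $l$ such words lies in $W_{ln'}(x^+;\eps,C)$, where $\eps=(\log2)/n'$ and $C=n'\|\varphi\|+\log 2$. Moreover,
\[
Z_{ln'}(q\varphi;\eps,C)\ge\Big(c_1\int\|A_w\|^{-2q}\,dm^n(w)\Big)^l,
\]
with $c_1>0$ independent of $n$ and $l$. Letting $l\to\infty$ and then $n\to\infty$ gives $Q(q\varphi)\ge\sk(-2q)$.
\end{proof}

\subsection{Proof of Theorem~\ref{t:C}}

Take $\Omega=\operatorname{supp}m$. The function $\sk$ is continuous and nondecreasing, so it is constant on $(-\infty,t_0]$. By Lemma~\ref{l:L2} and Proposition~\ref{p:k}, we have $\sk(-1)<0=\sk(0)$, and hence $t_0<0$. For $t>t_0$, Theorem~\ref{t:abstract} applies to $\psi=-t\varphi/2$. It gives analyticity, and it gives $\sk''>0$ unless $\sk$ is affine.

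Suppose that $\sk$ is affine. Let $\lambda$ be the Lyapunov exponent of $m$. Jensen's inequality gives $\sk(t)\ge\lambda t$ for all $t$, so $\sk(t)=\lambda t$. The sequence $\int\|A_w\|^{-1}dm^n$ is supermultiplicative, hence at most $e^{n\sk(-1)}$. That is,
\[
\int e^{-(\log\|A_w\|-n\lambda)}\,dm^n(w)\le1\qquad\text{for all }n.
\]
On the other hand, under our hypotheses $(\log\|A_w\|-n\lambda)/\sqrt n$ converges in law to a centered Gaussian with positive variance \cite[Theorem 1.1]{BQ}. So these integrals tend to infinity, a contradiction. \qed

\subsection{Proof of Theorems~\ref{t:2} and~\ref{t:B}}

Let $F_{\mathbf A}$ be the skew-product generated by the maps $f_{A_i}$. We identify invariant measures on the one-sided and two-sided shifts.

Let $\nu$ be ergodic. If $\lambda_1(\nu)=0$, then all its lifts have exponent zero. If $\lambda_1(\nu)>0$, then by Oseledets' theorem it has exactly two ergodic lifts. They are carried by the graphs of the unstable and stable directions $E^u$ and $E^s$, and their exponents are $-2\lambda_1(\nu)$ and $2\lambda_1(\nu)$, respectively.

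In the second case, for almost every $\xi$ and any $x\in\Lambda\setminus\{E^s(\xi)\}$, we have $d(f_\xi^n(x),E^u(\sigma^n\xi))\to0$. By recurrence, $E^u\in\Lambda$ almost surely. So $\pi_*$ is an entropy-preserving bijection from $\cN$ onto the set of ergodic measures with $\lambda_1>0$, and $\chi=-2\lambda_1$ under this bijection.

With counting measure on the alphabet, Proposition~\ref{p:k} reads $P(q)=\log N+\sk(-2q)$. Jensen's inequality, applied to the cylinders of length $n$, gives $h(\nu)+t\lambda_1(\nu)\le\log N+\sk(t)$ for all invariant $\nu$ and all $t$. Hence a measure with $\lambda_1=0$ has entropy at most $\log N+\inf\sk$. For $t>t_0$ this is less than $\log N+\sk(t)$. Theorem~\ref{t:2} now follows from Proposition~\ref{p:eq} with $q=-t/2$ and the ergodic decomposition.

Finally, let $\mathbf A\in\fE_{N,\rm shyp}$. It is shown in \cite[Section 2]{DGR19} that $F_{\mathbf A}\in\SP$ and that $h_{\rm top}(\cL^+_{\mathbf A}(\alpha))=\cE(-2\alpha)$ for $0\le\alpha\le\lambda_{\max}=-\alpha_{\min}/2$. Theorem~\ref{t:B} follows from Theorem~\ref{t:A} and the bijection above. \qed

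\appendix
\section{A $C^1$ example: Proof of Proposition~\ref{p:C1}}

The mechanism is that of Hofbauer's potentials \cite{Hof}. On $\bS^1=\bR/\bZ$, let $|x|$ be the distance to $0$. Put $\omega(x)=(\log(1/|x|))^{-1/2}$ and $\omega(0)=0$. Define $f_0$ by $f_0(0)=0$ and $f_0'=\gamma e^{\omega}$, where $\gamma\in(0,1)$ is chosen so that $\int f_0'=1$.

The map $f_0$ is odd, and it is strictly convex on $[0,1/2]$. So its only fixed points are a hyperbolic attractor at $0$ and a hyperbolic repeller at $1/2$. Let $f_1(x)=x+t$. For irrational $t$ we have $F\in\SP$, by \cite[Proposition 8.8]{DGR17}. Clearly $\alpha_{\min}=\log\gamma$, and there is $c>0$ such that every invariant $\mu$ satisfies
\begin{equation}\label{e:cost}
\chi(\mu)-\alpha_{\min}\ge c\int\omega(x)\,d\mu.
\end{equation}

\emph{Choice of $t$.} Let $w$ be a word of length $\ell$ with $j\ge1$ letters equal to $1$. The lift of $t\mapsto f_w(0)$ has derivative at least $\gamma^\ell$, and it increases by $j$ over $[0,1]$. Hence the set $\{t\in[0,1]\colon|f_w(0)|<e^{-M\ell}\}$ has measure at most $2\ell\gamma^{-\ell}e^{-M\ell}$. For large $M$, these bounds sum to less than $1$ over all such words. Fix an irrational $t$ outside all these sets.

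Since $|f_w(0)|\le|f_w(x)|+\|f_0'\|^\ell|x|$, there is $M'$ such that $\max\{|x|,|f_w(x)|\}\ge e^{-M'\ell}$ for every $x$ and every such word. Therefore
\begin{equation}\label{e:omega}
\omega(x)+\omega(f_w(x))\ge(M'\ell)^{-1/2}.
\end{equation}

\emph{Entropy estimate.} Let $\mu$ be ergodic, and put $\tau_\ell=\mu\{\xi_0=1,\ \xi_1=\dots=\xi_{\ell-1}=0\}$. The translates of this event to the positions $0,\dots,\ell-1$ are disjoint. On each of them, the word $(\xi_0,\dots,\xi_{\ell-1})$ contains a $1$. By \eqref{e:omega},
\[
\ell\tau_\ell\le2\sqrt{M'\ell}\int\omega\,d\mu.
\]

If $\tau_1=0$, then $h(\mu)=0$. Otherwise, induce on $\{\xi_0=1\}$, where the return time generates the base dynamics. We use Abramov's formula, and bound the entropy of the return time by comparison with the probability vector $(1/(n(n+1)))_{n\ge1}$. This gives
\[
h(\mu)\le\sum_{n\ge1}(\tau_n-\tau_{n+1})\log\big(n(n+1)\big)\le\sum_{\ell\ge1}\frac{4\tau_\ell}\ell\le8\sqrt{M'}\sum_{\ell\ge1}\ell^{-3/2}\int\omega\,d\mu.
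\]
By \eqref{e:cost}, there is $C$ such that $h(\mu)\le C(\chi(\mu)-\alpha_{\min})$ for every ergodic $\mu$.

By (F2), it follows that $\cE(\alpha)\le C(\alpha-\alpha_{\min})$ on $[\alpha_{\min},0)$. So the slope of $\cE$ at $\alpha_{\min}$ is finite. It also follows that $\cP_{<0}(q)=q\alpha_{\min}$ for $q\le-C$. If $\cP_{<0}$ were analytic on $(-\infty,0)$, this identity would extend up to $q=0$. That contradicts $\cP_{<0}(0)=\log2$. \qed

\begin{thebibliography}{99}

\bibitem{AMS} H. Abels, G. A. Margulis, G. A. Soifer, \emph{Semigroups containing proximal linear maps}, Israel J. Math. 91 (1995).

\bibitem{BQ} Y. Benoist, J.-F. Quint, \emph{Central limit theorem for linear groups}, Ann. Probab. 44 (2016).

\bibitem{BCFT} K. Burns, V. Climenhaga, T. Fisher, D. J. Thompson, \emph{Unique equilibrium states for geodesic flows in nonpositive curvature}, Geom. Funct. Anal. 28 (2018).

\bibitem{BCS} J. Buzzi, S. Crovisier, O. Sarig, \emph{Strong positive recurrence and exponential mixing for diffeomorphisms}, arXiv:2501.07455.

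\bibitem{DGR17} L. J. D\'iaz, K. Gelfert, M. Rams, \emph{Nonhyperbolic step skew-products: ergodic approximation}, Ann. Inst. H. Poincar\'e Anal. Non Lin\'eaire 34 (2017).

\bibitem{DGR19} L. J. D\'iaz, K. Gelfert, M. Rams, \emph{Entropy spectrum of Lyapunov exponents for nonhyperbolic step skew-products and elliptic cocycles}, Comm. Math. Phys. 367 (2019), arXiv:1610.07167.

\bibitem{DGR22} L. J. D\'iaz, K. Gelfert, M. Rams, \emph{Variational principle for nonhyperbolic ergodic measures: skew products and elliptic cocycles}, Comm. Math. Phys. 394 (2022).

\bibitem{DGRZ} L. J. D\'iaz, K. Gelfert, M. Rams, J. Zhang, \emph{Full flexibility of entropies among ergodic measures for partially hyperbolic diffeomorphisms}, arXiv:2505.03079.

\bibitem{Fur} H. Furstenberg, \emph{Noncommuting random products}, Trans. Amer. Math. Soc. 108 (1963).

\bibitem{GL} Y. Guivarc'h, \'E. Le Page, \emph{Spectral gap properties for linear random walks and Pareto's asymptotics for affine stochastic recursions}, Ann. Inst. H. Poincar\'e Probab. Stat. 52 (2016).

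\bibitem{Hen} H. Hennion, \emph{Sur un th\'eor\`eme spectral et son application aux noyaux lipchitziens}, Proc. Amer. Math. Soc. 118 (1993).

\bibitem{Hof} F. Hofbauer, \emph{Examples for the nonuniqueness of the equilibrium state}, Trans. Amer. Math. Soc. 228 (1977).

\bibitem{IV} D. Ioffe, Y. Velenik, \emph{Ballistic phase of self-interacting random walks}, in: Analysis and Stochastics of Growth Processes and Interface Models, Oxford Univ. Press, 2008.

\bibitem{Kat} T. Kato, \emph{Perturbation Theory for Linear Operators}, Springer, 1966.

\bibitem{Kes} H. Kesten, \emph{On the number of self-avoiding walks}, J. Math. Phys. 4 (1963).

\bibitem{LW} F. Ledrappier, P. Walters, \emph{A relativised variational principle for continuous transformations}, J. London Math. Soc. 16 (1977).

\bibitem{LP} \'E. Le Page, \emph{Th\'eor\`emes limites pour les produits de matrices al\'eatoires}, Lecture Notes in Math. 928, Springer, 1982.

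\bibitem{Mal} D. Malicet, \emph{Random walks on $\mathrm{Homeo}(S^1)$}, Comm. Math. Phys. 356 (2017).

\bibitem{MQ} R. Mohammadpour, A. Quas, \emph{Non-unique equilibrium measures and freezing phase transitions for matrix cocycles for negative $t$}, arXiv:2507.01148.

\bibitem{MV} R. Mohammadpour, P. Varandas, \emph{Statistical properties of equilibrium states for fiber-bunched matrix cocycles and applications}, arXiv:2508.05771.

\bibitem{PR} F. Przytycki, J. Rivera-Letelier, \emph{Nice inducing schemes and the thermodynamics of rational maps}, Comm. Math. Phys. 301 (2011).

\bibitem{Rus23} T. Rush, \emph{On the superadditive pressure for 1-typical, one-step, matrix-cocycle potentials}, arXiv:2308.16694.

\bibitem{Rus26} T. Rush, \emph{Frostman dimension of Furstenberg measure for $\SL$ random matrix products}, arXiv:2601.14061.

\bibitem{Sar} O. Sarig, \emph{Subexponential decay of correlations}, Invent. Math. 150 (2002).

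\bibitem{Ser} C. Sert, \emph{Large deviation principle for random matrix products}, Ann. Probab. 47 (2019).

\bibitem{TY} A. Tahzibi, J. Yang, \emph{Invariance principle and rigidity of high entropy measures}, Trans. Amer. Math. Soc. 371 (2019).

\end{thebibliography}
\end{document}
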